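\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\bF}{\mathbf F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}

\begin{document}
\title[Irreducible $\pi_1$-trivial curves and Nori's question]{Irreducible $\pi_1$-trivial curves of positive self-intersection and Nori's question}
\author{Claude}
\date{Autonomous unpublished manuscript}

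\begin{abstract}
Nori asked whether the fundamental groups of the normalized components of a divisor of positive self-intersection normally generate a subgroup of finite index in the fundamental group of the ambient surface. We show that this fails in the strongest way already for one irreducible curve. There is a smooth complex projective surface with infinite \'etale fundamental group which contains an irreducible nodal curve of positive self-intersection whose normalization lifts to the universal cover. In particular, the theorems of Lasell--Ramachandran and Hao on linear representations do not extend to the fundamental group itself, and Hao's does not extend even for prime divisors.
\end{abstract}

\maketitle

\section{Introduction}

By the Lefschetz theorem, an irreducible curve $C$ with $C^2>0$ on a smooth projective surface $X$ carries the whole fundamental group of $X$. If $C$ is singular, some of its loops pass from one branch to another and disappear in the normalization. Nori \cite{Nori83} proved that the remaining loops still generate a subgroup of finite index when $C$ is nodal and $C^2$ exceeds twice the number of nodes. He asked what survives without such a bound (see also \cite[Problem 2.4]{Lib21}).

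\begin{question}[Nori]\label{Q}
Let $D$ be an effective divisor with $D^2>0$ on a smooth projective surface $X$. Consider the normal subgroup of $\pi_1(X)$ generated by the images of the fundamental groups of the normalized components of $D$. Does it have finite index? In particular, is $\pi_1(X)$ finite if $X$ contains a rational curve of positive self-intersection?
\end{question}

The extreme case of the question is the one where all these images are trivial; one then calls $D$ \textsl{$\pi_1$-trivial}. If they are finite, $D$ is \textsl{$\pi_1$-small}. Linear representations cannot detect a counterexample of this kind. Lasell and Ramachandran \cite{LR96} proved this for unions of rational curves, and Hao proved a quasiprojective generalization, whose projective case reads as follows.

\begin{theorem}[Hao {\cite[Theorem 1.4]{Hao21}}]\label{Thm:Hao}
Let $X$ be a smooth projective variety of dimension $d\geq2$, let $H$ be ample, and let $D$ be a $\pi_1$-small divisor with $D^2\cdot H^{d-2}>0$. Then every representation $\pi_1(X)\to\mathrm{GL}(m,\C)$ has finite image.
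\end{theorem}

Our main result is that the group itself can be infinite, even when $D$ is a single irreducible curve.

\begin{theorem}\label{Thm:main}
There exist a smooth projective surface $Y$ and an irreducible nodal curve $C\subset Y$, with normalization $\widehat C$, such that
\begin{enumerate}
\item $C^2>0$,
\item the homomorphism $\pi_1(\widehat C)\to\pi_1(Y)$ is trivial, and
\item $\pi_1(Y)$ is infinite, and so is its profinite completion.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) For this curve the normal subgroup in Question \ref{Q} is trivial. Thus $\pi_1(Y)$ is generated by loops through the nodes of $C$ alone, and it is still infinite.

(b) The curve $C$ we construct is not rational. Theorem \ref{Thm:rat} below has rational components but is reducible. We have not obtained both properties at once, so the case of a single irreducible rational curve in Question \ref{Q} remains open.

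(c) Two recent constructions are close to ours. The counterexample to the Shafarevich conjecture in \cite{OAI26} contains a connected union of rational curves whose fundamental group has infinite image. That curve lies in a fibre, so it supports no divisor of positive self-intersection. The surfaces of Hu and Wu \cite{HW26} have infinite fundamental groups without nontrivial linear representations, but they contain no $\pi_1$-small curve.
\end{remark}

Taking products shows that Theorem \ref{Thm:Hao} is optimal in every dimension.

\begin{corollary}\label{Cor}
For every $d\geq2$ there are a smooth projective variety of dimension $d$, an ample divisor $H$ and a $\pi_1$-trivial prime divisor $D$ on it with $D^2\cdot H^{d-2}>0$, such that the \'etale fundamental group is infinite.
\end{corollary}

The surface $Y$ is built from an auxiliary fibred surface.

\begin{theorem}\label{Thm:rat}
There is a smooth projective surface $X$ with a morphism $X\to\PP^1$ having a section $\Sigma$ and a fibre $X_0$ with only rational components, such that $\pi_1(X)$ has an infinite residually finite quotient.
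\end{theorem}

Here $(\Sigma+kX_0)^2>0$ for large $k$. So the linearity assumption in the theorem of Lasell and Ramachandran cannot be dropped.

We now describe the proofs. For Theorem \ref{Thm:rat} we follow the plan of Bogomolov and Katzarkov \cite{BK98}, which starts from a degenerating family of curves. As in \cite{OAI26}, we obtain an infinite quotient from a weighted Golod--Shafarevich inequality, and we extend it over a compactification by separating the local groups at the boundary. The difference is that our base must remain $\PP^1$. Hence the entire monodromy group has to act trivially on the quotient, and not only a deep subgroup of it. We use the line punctured at $1,z,\dots,z^{n-1}$. This family has about $n^2$ singular fibres, but after adjoining a few Galois automorphisms the pro-$2$ monodromy needs only $n+o(n)$ generators. (Galois actions with few generators are also the key to the arithmetic surfaces of \cite{Che26,KP26}.) These generators satisfy many quadratic relations. In a suitable open subgroup of the fibre group, the relations make enough of the invariance conditions redundant.

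To merge the components into one curve, we take a pencil on $X$ with a member supported on $\Sigma\cup X_0$, and replace each curve of the pencil by a complete linear system on it. A linear system is irreducible even when the curve is not. The fundamental group of $X$ survives in the covering which orders the points of a divisor. A computation in the spirit of those for Galois closures of generic projections \cite{Lie10} shows that the special fibre stays $\pi_1$-small. We then cut down to a surface and finish with two ramified coverings.

\subsection*{Notation}
\begin{itemize}
\item Varieties are complex, and base points are suppressed when they play no role.
\item A \textsl{meridian} of a prime divisor is the boundary of a small disc transverse to it at a general point.
\item Subgroups of pro-$2$ groups are closed, and generation is topological.
\end{itemize}

\section{Preliminaries}

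\subsection{$\pi_1$-small divisors and the Lefschetz theorem}

\begin{definition}
A prime divisor on a smooth variety $X$ is \textsl{$\pi_1$-small} (resp.\ \textsl{$\pi_1$-trivial}) if the fundamental group of a desingularization of it has finite (resp.\ trivial) image in $\pi_1(X)$. A divisor has one of these properties if all its components do.
\end{definition}

Let $Z$ be a proper closed subvariety of a smooth variety $W$. Then $\pi_1(W-Z)\to\pi_1(W)$ is surjective, and its kernel is normally generated by the meridians of the components of codimension one. We use this constantly, together with the following theorem (\cite{HL85}, \cite[Part II, \S1.2]{GM88}).

\begin{theorem}[Hamm--L\^e, Goresky--MacPherson]\label{Thm:Lef}
Let $W$ be a smooth connected quasiprojective variety and $f\colon W\to\PP^M$ a morphism with finite fibres. For a general linear subspace $\Lambda$ of codimension at most $\dim W-2$, the variety $f^{-1}(\Lambda)$ is smooth and connected, and $\pi_1(f^{-1}(\Lambda))\to\pi_1(W)$ is an isomorphism.
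\end{theorem}

\subsection{Weighted presentations of pro-$2$ groups}\label{sect:weights}

Let $\bF$ be the free pro-$2$ group on $g_0,\dots,g_{n-1}$. Embed it in $A=\F_2\langle\!\langle T_0,\dots,T_{n-1}\rangle\!\rangle$ by $g_i=1+T_i$, and let $\fa\subset A$ be the augmentation ideal. The \textsl{degree} and the \textsl{leading term} of $g\in\bF$ are those of the lowest homogeneous part of $g-1$, and $\deg1=\infty$. The leading terms span the free restricted Lie algebra $L\subset\F_2\langle T_0,\dots,T_{n-1}\rangle$. For a countable family $S$ of elements we put $|S|_t\coloneqq\sum_{s\in S}t^{\deg s}$. The degree is defined in the same way when the variables are given arbitrary positive integer weights. We use the Golod--Shafarevich theorem in the following form (see \cite{Ers12}).

\begin{theorem}[Golod--Shafarevich, Vinberg]\label{Thm:GS}
Let $R$ be a countable family in the free pro-$2$ group on a finite weighted set $\cY$. If $1-|\cY|_t+|R|_t<0$ for some $0<t<1$, then the pro-$2$ group $\langle\cY\mid R\rangle$ is infinite.
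\end{theorem}

Let $N\subset\bF$ be an open normal subgroup, and let $L_N\subset L$ be the span of its leading terms. Let $\overline U$ be the graded algebra associated with the augmentation filtration of $\F_2[\bF/N]$, and let $P(t)$ be its Hilbert polynomial. Put $\overline L_N\coloneqq L_N/([L_N,L_N]+L_N^{[2]})$. The next lemma is essentially the weighted Schreier formula of \cite{EJ13}.

\begin{lemma}\label{lem:Schreier}
\begin{enumerate}
\item Let $\cY\subset N$ be a set whose leading terms give a basis of $\overline L_N$. Then $N$ is free on $\cY$. If each $y\in\cY$ is given the weight $\deg y$, the weighted degree on $N$ is the restriction of $\deg$. Moreover $|\cY|_t=1+(nt-1)P(t)$.
\item For $r\in N$, the normal closure of $r$ in $\bF$ is the normal closure in $N$ of a finite family $S$ with $|S|_t\leq t^{\deg r}P(t)$.
\item For $v=\sum_iT_iu_i\in L_N$, let $\delta_i(v)$ be the image of $u_i$ in $\overline U$. Then $\delta_i$ factors through $\overline L_N$.
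\end{enumerate}
\end{lemma}

\begin{proof}
By the theorems of Jennings and Lazard \cite[Chapters 11, 12]{DDMS99}, $\overline U$ is the restricted enveloping algebra of $L/L_N$. Also, there are $h_1,\dots,h_s\in\bF$ such that the products $h_1^{\epsilon_1}\cdots h_s^{\epsilon_s}$ with $\epsilon_i\in\{0,1\}$ represent the cosets of $N$, and $P(t)=\prod_i(1+t^{\deg h_i})$.

(1) By Witt's theorem \cite[Chapter 2]{Bah87}, $L_N$ is a free restricted Lie algebra, and the leading terms of $\cY$ are free generators. So $\cY$ generates $N$, and its leading terms generate a free associative algebra. Hence the substitution $Y_y\mapsto y-1$ preserves the weighted degree of every power series in variables $Y_y$. This gives the first two assertions. The Poincar\'e--Birkhoff--Witt theorem gives $(1-nt)^{-1}=(1-|\cY|_t)^{-1}P(t)$, which is the third.

(2) By induction on $s$, the conjugates of $r$ by the above products generate the same group as the commutators $[\dots[r,h_{i_1}],\dots,h_{i_j}]$ with $i_1<\dots<i_j$ and $j\geq0$. Take these commutators for $S$.

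(3) The map $\delta_i$ kills $vv'$ for all $v,v'\in L_N$, because $v'$ maps to zero in $\overline U$.
\end{proof}

Let $\cA_j$ be the group of automorphisms $\phi$ of $\bF$ with $\phi(T_i)\equiv T_i\bmod\fa^{j+1}$ for all $i$. The group $\cA_1$ is pro-$2$. For $\phi\in\cA_j$, the operator $\phi-1$ raises degrees by at least $j$ and induces a derivation $\partial_j\phi$ of degree $j$ of $\F_2\langle T_0,\dots,T_{n-1}\rangle$. The map $\partial_j$ is a homomorphism with kernel $\cA_{j+1}$, and $\partial_2[\phi,\psi]=[\partial_1\phi,\partial_1\psi]$. If $g$ has leading term $v$, then $\deg(g^{-1}\phi(g))\geq\deg g+j$, and the leading term of $g^{-1}\phi(g)$ is $\partial_j\phi(v)$ whenever the latter is nonzero.

\section{Rational curves on fibred surfaces}

In this section we prove Theorem \ref{Thm:rat}. Let $n=300\ell$ be large, and put
\[
B\coloneqq\Big\{z\in\C^*\ \Big|\ \prod_{d=1}^{n-1}(z^d-1)\neq0\Big\},\qquad
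U\coloneqq\Big\{(z,x)\in B\times\C\ \Big|\ \prod_{i=0}^{n-1}(x-z^i)\neq0\Big\}.
\]
The projection $U\to B$ is a fibre bundle with the section $x=0$. With base point $(\frac12,0)$ we have $G\coloneqq\pi_1(U)=F\rtimes M$. Here $M=\pi_1(B)$, and $F$ is free on loops $g_i$ around the points $2^{-i}$. For $0\leq i<n$, let $\gamma_i\in F$ be freely homotopic to the circle $|x|=2^{-i+1/2}$. Put
\[
R_0\coloneqq\{g_i^2,\ \gamma_i^2\mid0\leq i<n\}.
\]

\begin{proposition}\label{prop:quotient}
For large $\ell$ there are a subgroup $G'\subset G$ of finite index, an infinite pro-$2$ group $\Gamma$, and a homomorphism $\rho\colon G'\to\Gamma$ with dense image, such that
\begin{enumerate}
\item $\ker\rho$ contains $M$ and all $G$-conjugates of the elements of $R_0$, and
\item every element of $\rho(G')$ has finite order.
\end{enumerate}
\end{proposition}

\subsection{Generators and relations for the monodromy}

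Let $\bF$ be the pro-$2$ completion of $F$. The family, the section and the base point are defined over $\Q$. Therefore $\widehat M\rtimes\mathrm{Gal}(\overline\Q/\Q)$ acts on $\bF$, where $\widehat M$ is the profinite completion of $M$. The punctures $2^{-i}$ are rational, so each element sends $g_i$ to a conjugate of $g_i^c$ with $c\in\Z_2^\times$. In particular it acts by an element of $\cA_1$.

Choose Galois elements $\sigma_1,\dots,\sigma_r$ generating the Galois group of the field of all roots of unity of order less than $n$. We may take $r$ to be at most one more than the number of primes below $n$, so $r=o(n)$. Let $\cM\subset\cA_1$ be the closed subgroup generated by the images of $M$ and of the $\sigma_j$.

For $i\neq j$, let $\theta_{ij}=\theta_{ji}$ be the derivation which sends $T_i$ and $T_j$ to $[T_i,T_j]$ and kills the other variables. Put
\[
\beta_e\coloneqq\sum_{j-i=e}\theta_{ij}\qquad(1\leq e<n).
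\]

\begin{lemma}\label{lem:gens}
The group $\cM$ is generated by $n+r$ elements $\tau_0,\phi_1,\dots,\phi_{n-1},\sigma_1,\dots,\sigma_r$ with $\partial_1\phi_e=\beta_e$.
\end{lemma}

\begin{proof}
Let $\tau_0$ be the monodromy around $z=0$. For $1\leq d<n$, let $\tau_d$ be the monodromy around one primitive $d$-th root of unity. Suppose that a character $\chi\colon\cM\to\F_2$ kills all $\tau_d$ and all $\sigma_j$. Its pullback to $M$ is a class in $H^1(B,\F_2)$ invariant under the $\sigma_j$. By Kummer theory, its values on the loops around the punctures of $B\subset\C$ are therefore constant on Galois orbits. So $\chi=0$. As $\cM$ is pro-$2$, the $\tau_d$ and the $\sigma_j$ generate it.

For $d\geq1$, the element $\tau_d$ comes from a pure braid on the strands $0,1,z,\dots,z^{n-1}$. The linking number of two strands is the order of their difference at the chosen root of unity. It equals $1$ for the strands $z^i,z^j$ with $d\mid j-i$, and $0$ for all other pairs. The Dehn twist along a curve enclosing only $z^i$ and $z^j$ has $\partial_1=\theta_{ij}$, and $\partial_1$ factors through the abelianization of the pure braid group. Hence $\partial_1\tau_d=\sum_{d\mid e}\beta_e$. Define $\phi_e\coloneqq\tau_e\prod_{e\mid e',\,e<e'<n}\phi_{e'}^{-1}$ by descending induction on $e$.
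\end{proof}

Put $J\coloneqq\{100\ell,\dots,200\ell\}$ and $J'\coloneqq\{200\ell+1,\dots,n-1\}$.

\begin{lemma}\label{lem:rels}
For $e\in J$ and $e'\in J'$ there is $\rho_{ee'}\in\cM\cap\cA_3$ such that $\phi_{e'}\phi_e\phi_{e'}^{-1}$ lies in the subgroup generated by $\rho_{ee'}$ and $\phi_1,\dots,\phi_{200\ell}$.
\end{lemma}

\begin{proof}
The derivations satisfy the infinitesimal braid relations $[\theta_{ij},\theta_{kl}]=0$ and $[\theta_{ij},\theta_{ik}+\theta_{jk}]=0$ for distinct indices. In characteristic $2$, it follows that for $i<j<k$ the three brackets formed from $\theta_{ij},\theta_{jk},\theta_{ik}$ are equal. Call their common value $\omega_{ijk}$. Let $\Omega(p,q)$ be the sum of the $\omega_{ijk}$ with $(j-i,k-j)=(p,q)$, plus the sum of those with $(j-i,k-j)=(q,p)$. Then $\Omega$ is symmetric, $\Omega(p,p)=0$, and $\Omega(p,q)=0$ when $p+q\geq n$. Counting the triples with one side of length $p$ and one of length $q$ gives
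\begin{equation}\label{eq:euclid}
[\beta_p,\beta_q]=\Omega(p,q)+\Omega(p,q-p)\qquad(p<q).
\end{equation}
By induction on $p+q$, the derivation $\Omega(p,q)$ is a sum of brackets $[\beta_a,\beta_b]$ with $a,b\leq\max(p,q)$.

We have $e+e'\geq n$ and $e,\,e'-e\leq200\ell$. So \eqref{eq:euclid} shows that $[\beta_e,\beta_{e'}]=\Omega(e,e'-e)$ is a sum of brackets $[\beta_a,\beta_b]$ with $a,b\leq200\ell$. Let $\psi$ be the corresponding product of commutators $[\phi_a,\phi_b]$. Then $\rho_{ee'}\coloneqq\psi^{-1}\phi_{e'}\phi_e\phi_{e'}^{-1}\phi_e^{-1}$ lies in $\cA_2$ and is killed by $\partial_2$.
\end{proof}

\subsection{An infinite quotient}

\begin{proof}[Proof of Proposition \ref{prop:quotient}]
Put $I_1\coloneqq\{0,\dots,3\ell-1\}$, $I_2\coloneqq\{3\ell,\dots,n-1\}$ and $t\coloneqq1.01/n$. Thus $|I_1|\,t=0.0101$ and $|I_2|\,t=0.9999$. Fix an integer $k$ with $0.9999^{k-2}<0.1$. All asymptotic statements refer to $n\to\infty$ with $k$ fixed.

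\subsubsection*{Step 1.} We choose an open subgroup.

Let $K\subset\bF$ be the normal subgroup generated by the $\cM$-orbit of $R_0$. Let $N$ be the normal subgroup generated by $K$, the $g_i$ with $i\in I_1$, and all elements of degree at least $k$. It is open and $\cM$-invariant. We use the notation of Section \ref{sect:weights} for $N$. The algebra $\overline U$ is a quotient of the free algebra $U_2\coloneqq\F_2\langle T_j\mid j\in I_2\rangle$, so
\begin{equation}\label{eq:PV}
P(t)\leq(1-0.9999)^{-1}=10^4,\qquad 1+(nt-1)P(t)\leq101.
\end{equation}

We claim that for $j<k$ the kernel of $U_2\to\overline U$ has dimension $O(n^{j-1})$ in degree $j$. This dimension is at most that of the image in $A/\fa^{j+1}$ of the ideal generated by $K-1$. That image is spanned by the elements
\[
u\cdot\big((\psi_1-1)\cdots(\psi_s-1)(w-1)\big)\cdot u',
\]
where $w\in R_0$, the $\psi_i$ are among the generators in Lemma \ref{lem:gens}, and $u,u'$ are monomials with $\deg u+\deg u'+s+2\leq j$. Since $|R_0|\leq 2n$ and $n+r\leq2n$, there are $O(n^{j-1})$ such elements. This proves the claim.

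\subsubsection*{Step 2.} Many free generators of $N$ can be taken of the form $\tilde v^{-1}\phi_e(\tilde v)$ with $\tilde v\in N$ and $e\in J$.

Let $1\leq s\leq k-2$. Take $i\in I_1$, $e\in J$ and $j_1,\dots,j_s\in I_2$ with $j_1<100\ell$. The element
\[
v=[\dots[T_i,T_{j_1}],\dots,T_{j_s}]
\]
is the leading term of the corresponding group commutator $\tilde v\in N$. We compute $\delta_{i'}(\beta_ev)$ for $i'\in I_1$. Monomials with two letters from $I_1$ contribute zero, so $\delta_{i'}(\beta_ev)=0$ for $i'\neq i$. Since $i<e$, we have $\beta_eT_i=[T_i,T_{i+e}]$. Hence $\delta_i(\beta_ev)$ is the image in $\overline U$ of
\begin{equation}\label{eq:vector}
T_{i+e}\,u+\overline\beta_e(u)\in U_2,\qquad u=T_{j_1}\cdots T_{j_s},
\end{equation}
where $\overline\beta_e$ is the derivation induced by $\beta_e$ on $U_2$.

Now $\overline\beta_eT_{j_1}=[T_{j_1},T_{j_1+e}]$. So the part of \eqref{eq:vector} formed by the monomials whose first index is at least $100\ell$ is $(T_{i+e}+T_{j_1+e})\,u$. Because $i<j_1$, these elements are linearly independent for fixed $i$ and varying $(e,u)$. By Step 1 and Lemma \ref{lem:Schreier}(3), the elements $\beta_ev$ of degree $s+2$ span a subspace of $\overline L_N$ of dimension at least
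\[
|I_1|\cdot|J|\cdot97\ell\cdot|I_2|^{s-1}-O(n^{s+1}).
\]
By Lemma \ref{lem:Schreier}(1), $N$ has a free basis $\cY$ containing a subset $\cY'$ of elements $\tilde v^{-1}\phi_e(\tilde v)$ such that
\[
|\cY'|_t\geq0.0101\cdot\frac{1.01}3\cdot\frac{0.97\cdot1.01}3\cdot\frac{1-0.9999^{k-2}}{1-0.9999}-o(1).
\]
Thus $|\cY'|_t>9$ for large $n$. Also $|\cY|_t\leq101$ by \eqref{eq:PV}.

\subsubsection*{Step 3.} We impose relations which make $\cM$ act trivially.

Let $R\subset N$ consist of the following elements:
\begin{enumerate}
\item[(a)] $y^{-1}\psi(y)$, for $y\in\cY$ and $\psi\in\{\tau_0,\phi_1,\dots,\phi_{200\ell},\sigma_1,\dots,\sigma_r\}$;
\item[(b)] $y^{-1}\rho_{ee'}(y)$, for $y\in\cY$, $e\in J$ and $e'\in J'$;
\item[(c)] $y^{-1}\phi_{e'}(y)$, for $e'\in J'$ and only for $y\in\cY-\cY'$;
\item[(d)] the families given by Lemma \ref{lem:Schreier}(2) for the elements of $R_0$.
\end{enumerate}
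Let $\pi\colon N\to\langle\cY\mid R\rangle$ be the quotient map. The automorphisms $\psi\in\cM$ with $\pi\circ\psi=\pi$ form a closed subgroup. By (a), (b) and Lemma \ref{lem:rels}, it contains $\phi_{e'}\phi_e\phi_{e'}^{-1}$ for all $e\in J$ and $e'\in J'$. For $y=\tilde v^{-1}\phi_e(\tilde v)\in\cY'$ we therefore have $\pi(y)=1$ and
\[
\pi(\phi_{e'}y)=\pi(\phi_{e'}\tilde v)^{-1}\,\pi\big((\phi_{e'}\phi_e\phi_{e'}^{-1})(\phi_{e'}\tilde v)\big)=1.
\]
Together with (c), this gives $\pi\circ\phi_{e'}=\pi$. So $\pi$ is $\cM$-invariant. By (d), it then kills $K$.

\subsubsection*{Step 4.} The quotient is infinite.

Adding the contributions of (a)--(d), we get
\[
|R|_t\leq(n+r)t\,|\cY|_t-|J'|\,t\,|\cY'|_t+n^2t^3|\cY|_t+2nt^2P(t).
\]
Here $(n+r)t=1.01+o(1)$ and $|J'|\,t>1/3$ for large $n$. The last two terms are $o(1)$. Hence
\[
1-|\cY|_t+|R|_t\leq1+0.01\cdot101-3+o(1)<-\tfrac12.
\]
For each element $u$ of the countable group $N\cap F$, add a relation $u^{2^c}$. Choose the exponents so large that these relations contribute less than $\frac12$ in total. The resulting quotient $\Gamma$ of $N$ is infinite by Theorem \ref{Thm:GS}. Put $G'\coloneqq(N\cap F)\rtimes M$. By Step 3, the map $N\cap F\to\Gamma$ extends to a homomorphism $\rho$ on $G'$ which is trivial on $M$. The $G$-conjugates of the elements of $R_0$ lie in $K$, so $\rho$ kills them.
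\end{proof}

\subsection{The fibred surface}

\begin{proof}[Proof of Theorem \ref{Thm:rat}]
Blow up $\PP^1_z\times\PP^1_x$ at $(0,0)$ and at the successive infinitely near points on $x=0$, for a total of $n-1$ times. The fibre $z=0$ becomes a chain $E_0,\dots,E_{n-1}$, where $x/z^i$ is a coordinate on $E_i$. The section $x=z^i$ meets $E_i$ transversally at the point $1$. After further blow-ups away from $z=0$, we obtain a compactification $S$ of $U$ with simple normal crossing boundary.

For $s\in S-U$, let $L_s\subset G$ be the image of the fundamental group of the intersection of $U$ with a small neighbourhood of $s$. It is a finitely generated abelian group, defined up to conjugacy. The groups $gL_sg^{-1}\cap G'$ fall into finitely many $G'$-conjugacy classes, and their images under $\rho$ are finite by Proposition \ref{prop:quotient}(2). Choose an open normal subgroup $\Gamma_1\subset\Gamma$ which meets all these images trivially. Let $U''\to U$ be the finite covering corresponding to $G''\coloneqq\rho^{-1}(\Gamma_1)$. Let $X$ be the minimal resolution of the normalization of $S$ in $U''$.

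A meridian of a component of $X-U''$ lies in some $gL_sg^{-1}\cap G''$, so $\rho$ kills it. Hence $\rho$ induces a homomorphism $\pi_1(X)\to\Gamma_1$ with dense image. This image is infinite and residually finite. Since $M\subset G''$, the section $x=0$ lifts to a section $\Sigma$ of $z\colon X\to\PP^1$.

It remains to examine the fibre $X_0$ over $z=0$. The normalization of $S$ has only cyclic quotient singularities, whose exceptional curves are rational \cite[III.5]{BHPV04}. Every other component of $X_0$ covers some $E_i$. Let $\mathcal P\subset E_i$ be the complement of small discs around $0,1,\infty$. Moving $\mathcal P$ into a nearby fibre, its boundary loops become conjugates of $\gamma_{i+1}^{\pm1}$, $g_i^{\pm1}$ and $\gamma_i^{\pm1}$, where $\gamma_n\coloneqq1$. Their squares act trivially on the covering $U''\to U$ by Proposition \ref{prop:quotient}(1). So the monodromy over the displaced copy of $\mathcal P$ factors through $(\Z/2)^2$. The covering of $\mathcal P$ given by the components of $X_0$ is the quotient of this one by the monodromy around $z=0$. Thus each component over $E_i$ is dominated by the $(\Z/2)^2$-covering of $\PP^1$ branched at three points, which is rational.
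\end{proof}

\section{Irreducible $\pi_1$-trivial curves}

In this section we deduce Theorem \ref{Thm:main} from Theorem \ref{Thm:rat}. From now on the letters $F$, $B$, $N$, $P$, $L$ and $A$ are given new meanings.

\subsection{Ordered linear systems}

For a group $\Pi$ and an integer $N$, put
\[
P(\Pi,N)\coloneqq\{(g_1,\dots,g_N)\in\Pi^N\mid g_1\cdots g_N\in[\Pi,\Pi]\}.
\]
The next lemma is an ordered version of results on discriminant complements in \cite{DL81,Shi03}. We include a direct proof.

\begin{lemma}\label{lem:ordered}
Let $F$ be a smooth projective curve of genus $g\geq2$, and let $L$ be a line bundle of degree $N\geq2g+3$. Put $T\coloneqq\{(x_1,\dots,x_N)\in F^N\mid\sum x_h\in|L|\}$. There is a closed subset of $T$ of codimension at least $3$ whose complement $T^o$ is smooth and connected, and $\pi_1(T^o)\to\pi_1(F)^N$ is injective with image $P(\pi_1(F),N)$.
\end{lemma}

\begin{proof}
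The variety $T$ is a fibre of the Abel--Jacobi map $\alpha\colon F^N\to\mathrm{Pic}^N(F)$, and it has pure dimension $N-g$. A point $x$ is critical for $\alpha$ exactly when some nonzero holomorphic $1$-form $\omega$ vanishes at all $x_h$. So the critical set has dimension at most $g-1$. Let $T^o$ be its complement in $T$.

We first treat a general fibre. Pull $\alpha$ back to a proper map $\tilde\alpha\colon W\to\C^g$ over the universal cover. Then $W$ is connected and $\pi_1(W)=P(\pi_1(F),N)$. Use a Hermitian metric to identify each $\omega$ with a vector $\omega^\sharp\in\C^g$. Consider the pairs $(x,\omega)$ as above, with $x\in W$, for which $\omega$ has a multiple zero. They form a set of real dimension at most $2g-2$. Choose a regular value $p$ of $\tilde\alpha$ which is not of the form $\tilde\alpha(x)-\omega^\sharp$ for such a pair, and consider the proper function $|\tilde\alpha-p|^2$.

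Let $x$ be a critical point of this function outside $\tilde\alpha^{-1}(p)$. The form $\omega$ with $\omega^\sharp=\tilde\alpha(x)-p$ vanishes at all $x_h$, so it has only simple zeros. On $\ker d\tilde\alpha_x$, the Hessian is a positive multiple of the real part of the quadratic form $\sum_h\omega'(x_h)\xi_h^2$. This form is nondegenerate on $\C^N$, and $\ker d\tilde\alpha_x$ has codimension at most $g$. So the Hessian has at least $N-2g\geq3$ negative eigenvalues. After a small perturbation, Morse theory shows that $W$ is obtained from a tubular neighbourhood of $\tilde\alpha^{-1}(p)$ by attaching cells of dimension at least $3$. This proves the lemma for a general smooth fibre.

For an arbitrary fibre, cut $T$ by $N-g-2$ general hyperplanes of a projective embedding of $F^N$. The result is a smooth projective surface $S\subset T^o$ meeting every component of $T$. The same hyperplanes cut a nearby general fibre in a smooth surface, which is isotopic to $S$ in $F^N$. By the Lefschetz theorem, $S$ is connected and $\pi_1(S)$ maps isomorphically onto $P(\pi_1(F),N)$. So $T^o$ is connected, and $\pi_1(S)\simeq\pi_1(T^o)$ by Theorem \ref{Thm:Lef}.
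\end{proof}

\subsection{A group theoretic lemma}

\begin{lemma}\label{lem:group}
Let $V$ be a normal subgroup of $\Pi$, let $N\geq3$, and put $P=P(\Pi,N)$. Let $\Phi$ be a set of $N$-tuples $\phi=(\phi_1,\dots,\phi_N)$ of automorphisms of $\Pi$. Suppose that
\begin{enumerate}
\item for each $h$, the elements $\phi_h(g)g^{-1}$ with $\phi\in\Phi$ and $g\in\Pi$ normally generate $V$, and
\item any two entries of a tuple $\phi$ differ by conjugation by an element of $V$.
\end{enumerate}
Let $R$ be a normal subgroup of $P$ containing $\phi(u)u^{-1}$ for all $\phi\in\Phi$ and $u\in P$. Then $R$ contains every $(v_1,\dots,v_N)\in V^N$ with $v_1\cdots v_N\in[V,\Pi]$.
\end{lemma}

\begin{proof}
For $h\neq h'$, let $u_{hh'}(g)\in P$ have entries $g$ and $g^{-1}$ in the positions $h$ and $h'$, and $1$ elsewhere. Applying the hypothesis to $u_{hh'}(g)$, we find $w\in R$ with entries $v=\phi_h(g)g^{-1}$ and $\phi_{h'}(g)^{-1}g$ in these two positions, and $1$ elsewhere. For a third index $h''$ and $f\in\Pi$, the commutator of $w$ with $u_{hh''}(f)$ has the single nontrivial entry $[v,f]$. The group $P$ surjects onto each factor, so (1) gives $[V,\Pi]^N\subset R$.

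The group $\overline V\coloneqq V/[V,\Pi]$ is abelian. By (2), the two entries of $w$ have the classes $\bar v$ and $-\bar v$ in it. By (1), such classes $\bar v$ generate $\overline V$. So the image of $R\cap V^N$ in $\overline V^N$ contains all tuples with sum zero.
\end{proof}

\subsection{Two ramified coverings}

\begin{lemma}\label{lem:section}
Let $Y\to\PP^1$ be a smooth projective fibred surface with a section $\Sigma$. Suppose that some fibre $C$ is reduced, irreducible, nodal and $\pi_1$-small. Then there is a smooth projective surface with the same fundamental group which contains an irreducible nodal $\pi_1$-small curve of self-intersection $1$.
\end{lemma}

\begin{proof}
Blow up at least one point of $\Sigma-C$, so that $\Sigma^2=-a\leq-2$. An exceptional curve meets $\Sigma$ transversally in one point. So the meridian of $\Sigma$ is trivial in $\pi_1(Y-\Sigma)$, and $\pi_1(Y-\Sigma)=\pi_1(Y)$.

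The curve $\Sigma$ contracts to a rational singularity on a projective surface, and $aC+\Sigma$ descends to a Cartier divisor because it has degree zero on $\Sigma$ \cite{Art62}. Let $\Delta$ be the pullback of a sufficiently ample divisor from this surface. Then $|a\Delta-aC-\Sigma|$ is free and embeds $Y-\Sigma$. A general member $H$ is smooth, disjoint from $\Sigma$, and transverse to $C$. In the total space of $\mathcal O(\Delta-C)$, the equation $y^a=s_\Sigma s_H$ defines a smooth cyclic covering $Y_1\to Y$.

Over $Y-\Sigma$, the sections $y^a$ and $s_\Sigma s_H$, with $s_H$ varying, define a morphism with finite fibres from this total space to a projective space. The surface $Y_1$ is cut out there by a general hyperplane. Let $\Sigma_1\subset Y_1$ be the reduced preimage of $\Sigma$. By Theorem \ref{Thm:Lef}, $\pi_1(Y_1-\Sigma_1)\simeq\pi_1(Y-\Sigma)=\pi_1(Y)$. This isomorphism factors through the quotient $\pi_1(Y_1)$, so $\pi_1(Y_1)\simeq\pi_1(Y)$.

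The preimage $C_1$ of $C$ is nodal. It is irreducible, being totally ramified over $C\cap\Sigma$, and it is $\pi_1$-small. We have $C_1^2=0$, $C_1\cdot\Sigma_1=1$ and $\Sigma_1^2=-1$. Now blow down $\Sigma_1$.
\end{proof}

\begin{lemma}\label{lem:trivial}
Let $C$ be an irreducible nodal $\pi_1$-small curve on a smooth projective surface $Y$. There is a finite morphism $Y_1\to Y$ from a smooth surface which induces an isomorphism on $\pi_1$, and such that the pullback of $C$ is a reduced irreducible nodal $\pi_1$-trivial curve.
\end{lemma}

\begin{proof}
Let $q$ be the order of the image of $\pi_1(\widehat C)$. We may assume $q\geq2$. Take the \'etale covering of $\widehat C$ of degree $q$ defined by the kernel. Over each node of $C$, glue the $q$ points above one branch bijectively to the $q$ points above the other. This gives an \'etale covering $\nu\colon C'\to C$ with $C'$ irreducible.

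Let $\mathcal L$ be a sufficiently ample line bundle on $Y$. A general section of $\nu^*\mathcal L$ maps $C'$ birationally onto a curve $C_1$ in the total space of $\mathcal L|_C$. It takes $q$ distinct values over each node of $C$. Elsewhere at most two of its $q$ branches meet at any point, and they meet transversally. So $C_1$ is nodal. It is defined by the characteristic polynomial $y^q+\sum_{i=1}^qa_iy^{q-i}$ of the section. Extend each $a_i$ to a section of $\mathcal L^i$ on $Y$, and define $Y_1$ by
\[
y^q+\sum_{i=1}^q(a_i+s_Cb_i)\,y^{q-i}=0,\qquad b_i\in H^0(Y,\mathcal L^i(-C))\ \text{general}.
\]
This surface is smooth away from $C_1$ by Bertini's theorem. It is smooth at the smooth points of the Cartier divisor $C_1$, and it is \'etale over the nodes of $C$. At the other nodes of $C_1$ it is smooth because $b_q$ is general.

Apply Theorem \ref{Thm:Lef} to the total space of $\mathcal L$ over $Y-C$. We get $\pi_1(Y_1-C_1)\simeq\pi_1(Y-C)$. This isomorphism sends a meridian of $C_1$ to a meridian of $C$, so $\pi_1(Y_1)\simeq\pi_1(Y)$. The normalization of $C_1$ is the covering of $\widehat C$ chosen at the start. Hence $C_1$ is $\pi_1$-trivial.
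\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Take $X$ from Theorem \ref{Thm:rat}. After blowing up, $D\coloneqq\Sigma\cup X_0=\bigcup_iC_i$ is a simple normal crossing divisor with rational components. It is connected, because a fibration with a section has connected fibres. For large $k$, the divisor $\Sigma+kX_0$ has nonnegative degree on each $C_i$ and positive degree on $\Sigma$. Add a small multiple of each component on which the degree is already positive, and repeat. We reach a divisor with positive coefficients and positive degree on every $C_i$.

These conditions are open. By the prime number theorem, we can therefore choose distinct primes $e_i$ such that, with $e\coloneqq\prod_ie_i$ and $n_i\coloneqq e/e_i$, the divisor $A\coloneqq\sum_in_iC_i$ satisfies $A\cdot C_i>0$ for all $i$. By \cite[Theorem III.4.2]{Har70}, a multiple of $A$ defines a birational morphism $X\to\overline X$ onto a normal projective surface, which is an isomorphism near $D$. Let $X^*\supset D$ be the complement of the contracted curves.

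\subsubsection*{Step 1.} We construct a pencil and compute its monodromy.

Choose $m$ such that $mA$ is three times a very ample divisor on $\overline X$. The non-integral members of $|mA|$ on $\overline X$ form a set of codimension at least $2$. Indeed, such a member is singular at a smooth point of $\overline X$ or passes through a singular point of $\overline X$, and by Bertini's theorem the general member with either property at a given point is integral.

Let $d$ be an equation of $mA$, and let $w\in H^0(X,mA)$ be general. Then all curves $w=\lambda d$ with $\lambda\in\C$ are integral on $\overline X$. The curve $w=0$ is smooth, lies in $X^*$, and meets $D$ transversally at points $p_1,\dots,p_b$. There is at least one of these points on each $C_i$. Let $F\subset X^*$ be a smooth member of the pencil; for large $m$ its genus $g$ is at least $2$. Put
\[
\Pi\coloneqq\pi_1(F),\qquad V\coloneqq\ker(\Pi\to\pi_1(X^*)).
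\]

The smooth surface $\mathcal G\coloneqq\{w=\lambda d\}\subset X^*\times\C$ is the union of $X^*-D$ and the sections $\{p_j\}\times\C$. A meridian of such a section is a meridian of the component $C_i$ through $p_j$. So $\pi_1(\mathcal G)=\pi_1(X^*)$. On the other hand, the fibres of $\mathcal G\to\C$ are integral, so their meridians can be taken in any one section. Hence $\Pi\to\pi_1(X^*)$ is surjective. Moreover, for each $j$, the group $V$ is normally generated by the elements $\phi(u)u^{-1}$, where $u\in\Pi$ and $\phi$ runs through the monodromy automorphisms of $\pi_1(F,p_j)$.

Identify the groups $\pi_1(F,p_j)$ by means of paths in $F$. The $p_j$ are fixed points of $X^*$, so a path between two of them is homotopic in $X^*$ to its image under monodromy. Thus the automorphisms obtained at different base points differ by conjugation by elements of $V$.

\subsubsection*{Step 2.} After a base change, the pencil has a semistable limit with smooth total space.

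Put $\lambda=\tau^{-me}$, and let $\mathcal F$ be the normalization of $\{d=\tau^{me}w\}\subset X\times\PP^1_\tau$. The base change is totally ramified at the regular value $\lambda=0$, so the monodromy group is unchanged. Near $\tau=0$ there are three local models.
\begin{itemize}
\item At a point of $C_i$ other than a node or a base point, the equation is $x^{mn_i}=\tau^{me}$. Its branches $x=\zeta\tau^{e_i}$ are smooth.
\item At a point of $C_i\cap C_j$, the equation is $x^{mn_i}y^{mn_j}=\tau^{me}$. Since $e_i$ and $e_j$ are coprime, each branch is normalized by $x=u^{e_i}$, $y=v^{e_j}$, $\tau=\zeta uv$.
\item At a base point on $C_i$, the equation is $x^{mn_i}=\tau^{me}y$. It is normalized by $x=\tau^{e_i}\xi$, $y=\xi^{mn_i}$.
\end{itemize}
Here $\zeta$ denotes a root of unity. So $\mathcal F$ is smooth near $\tau=0$, and its fibre $F_0$ is reduced and nodal. Each component of $F_0$ maps onto some $C_i$. The base points give sections $S_1,\dots,S_b$ through distinct smooth points of $F_0$, and every component of $F_0$ meets one of them.

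For small $\tau$, the vanishing circles cut $F_\tau$ into subsurfaces $F^{(i)}$, one for each component of $F_0$. The map $F^{(i)}\to X^*$ is homotopic to a map into a rational curve $C_i$. So the loops in $F^{(i)}$ belong to $V$, and we obtain a homomorphism
\begin{equation}\label{eq:H1}
\bigoplus_iH_1(F^{(i)},\Z)\longrightarrow V/[V,\Pi].
\end{equation}
By the Mayer--Vietoris sequence, the kernel of $\bigoplus_iH_1(F^{(i)})\to H_1(F_\tau)$ is generated by the differences of the two copies of each vanishing circle. These copies are conjugate in $\Pi$. Hence \eqref{eq:H1} vanishes on that kernel.

\subsubsection*{Step 3.} We replace the curves by ordered linear systems.

Let $B\subset\PP^1$ consist of $0$ and the values of $\tau$ whose fibre is a smooth curve in $X^*$. Let $L\coloneqq\mathcal O(k\sum_jS_j)$ on $\mathcal F|_B$, with $k$ large, and put $N\coloneqq kb$. The linear systems $|L_\tau|$ form a projective bundle over $B$. Extend it to a projective bundle $\mathbf P\to\PP^1$. The canonical section $s_0$ of $L$ defines a section of $\mathbf P$. Let $\widetilde{\mathbf P}$ be the blow-up along it; its fibre $\widetilde{\mathbf P}_0$ is irreducible.

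By Lemma \ref{lem:ordered}, ordering the points of a divisor defines a Galois extension of the function field of $\mathbf P$ with group $\mathfrak S_N$. Let $\widehat Z$ be the normalization of $\widetilde{\mathbf P}$ in this extension. The group $\mathfrak S_N$ permutes the components of $\widehat Z_0$ transitively. We claim:
\begin{enumerate}
\item[(i)] outside a subset of codimension $2$ in $\widehat Z_0$, the variety $\widehat Z$ is smooth along $\widehat Z_0$, and $\widehat Z_0$ is a reduced normal crossing divisor;
\item[(ii)] $\widehat Z\to\PP^1$ has a section $\hat\sigma$ which passes through a smooth point of $\widehat Z$ at $\tau=0$, and whose coordinates in $F_\tau^N$ are the points $p_j$, each repeated $k$ times.
\end{enumerate}

Since $k$ is large, outside a subset of codimension $2$ in $|L_0|$ every divisor is finite and has at most one point of length greater than one, that point having length two. Near such a divisor, $\widehat Z$ is locally isomorphic to the incidence variety $\{(s,x)\mid s(x)=0\}$. The incidence variety is a projective bundle over $\mathcal F$. This proves (i) away from the exceptional divisor.

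Next consider a point of the exceptional divisor over $\tau=0$ given by a direction $s$ which vanishes at none of the points $S_j(0)$. The nearby points of $\widetilde{\mathbf P}$ are $[s_0-\eta s']$, where $s'$ is close to $s$ and $\eta$ is an equation of the exceptional divisor. Let $\xi_j$ be a rational function which is a local equation of $S_j$ at $S_j(0)$. Near that point the divisor is given by
\begin{equation}\label{eq:eis}
\xi_j^k=\eta\,\beta_j,\qquad\beta_j\coloneqq\xi_j^k\,s'/s_0,
\end{equation}
and $\beta_j$ is a unit. So $\widehat Z$ is locally obtained by adjoining $\eta^{1/k}$, and it is smooth over $\PP^1$ there. This finishes (i).

For (ii), choose $s'$ over the local ring of $\PP^1$ at $0$ such that $\beta_j|_{S_j}=1$ for all $j$. This is possible for large $k$. Put $\eta=\epsilon^k$. Then the $N$ solutions of \eqref{eq:eis} are defined over $\C(\tau)[[\epsilon]]$, and they give a $\C(\tau)[[\epsilon]]$-point of $\widehat Z$. Setting $\epsilon=0$ gives a $\C(\tau)$-point, that is, a section. At $\tau=0$ it passes through a point of the type just considered.

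By Verdier's generic triviality theorem \cite{Ver76}, there is an affine open set $B^o\subset B-\{0\}$ over which the smooth locus $\widehat Z^o$ of $\widehat Z$ is a topological fibre bundle containing $\hat\sigma$, with smooth irreducible fibres. Each fibre maps to $F_\tau^N$. It contains, as a dense open subset, the variety $T^o$ of Lemma \ref{lem:ordered} with finitely many points removed. So its fundamental group is a quotient of $P\coloneqq P(\Pi,N)$ through which the inclusion $P\subset\Pi^N$ factors. It is therefore $P$, and
\[
\pi_1(\widehat Z^o)=P\rtimes\pi_1(B^o).
\]
Here $\pi_1(B^o)$ is embedded by $\hat\sigma$. By (ii), it acts on each coordinate by the monodromy based at the corresponding point $p_j$.

\subsubsection*{Step 4.} We cut down to a surface.

Let $Q$ be the projectivized regular representation of $\mathfrak S_N$, and let $Q^o$ be the locus where the action is free. Its complement has codimension at least $3$, so $Q^o$ is simply connected. Put
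\[
Z\coloneqq(\widehat Z\times Q)/\mathfrak S_N,\qquad Z^o\coloneqq(\widehat Z^o\times Q^o)/\mathfrak S_N.
\]
The fibre $Z_0$ is irreducible. Let $\sigma\subset Z$ be the image of $\hat\sigma\times\{q\}$ for some $q\in Q^o$. It is a section of $Z\to\PP^1$.

Take hypersurfaces of large degree containing $\sigma$ in a projective embedding of $Z$. They generate the ideal of $\sigma$ and embed $Z-\sigma$. Let $Y_0$ be the intersection of $\dim Z-2$ general ones. It is an irreducible surface, and it avoids the image of $\widehat Z\times(Q-Q^o)$. Hence its preimage $Y_0'$ in $\widehat Z\times Q$ is an \'etale covering of it.

The surface $Y_0$ is smooth wherever $Z$ is. Away from $\sigma$ this is Bertini's theorem. Along $\sigma$ it holds because $\dim Z-2$ general sections of a globally generated bundle of rank $\dim Z-1$ on a curve are everywhere independent. By (i), (ii) and Bertini's theorem, $Y_0$ is smooth along its fibre $C_0\coloneqq Y_0\cap Z_0$, and this fibre is reduced, irreducible and nodal.

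Theorem \ref{Thm:Lef} gives $\pi_1((Y_0\cap Z^o)-\sigma)\simeq\pi_1(Z^o-\sigma)=\pi_1(Z^o)$. This isomorphism factors through the quotient $\pi_1(Y_0\cap Z^o)$, so $\pi_1(Y_0\cap Z^o)\simeq\pi_1(Z^o)$.

Replace $Y_0$ by a resolution which is an isomorphism over its smooth locus, and replace $Y_0'$ by the pullback covering. Then $Y_0'$ is connected, and we have a surjection
\[
P\rtimes\pi_1(B^o)\longrightarrow\pi_1(Y_0').
\]
The first coordinate defines a rational map $Y_0'\dashrightarrow X$, and hence a homomorphism $\pi_1(Y_0')\to\pi_1(X)$. It is surjective, because $P\to\Pi\to\pi_1(X)$ is. By Theorem \ref{Thm:rat}, $\pi_1(Y_0)$ has infinite profinite completion.

\subsubsection*{Step 5.} The fibre $C_0$ is $\pi_1$-small.

The subgroup $\pi_1(B^o)$ dies in $\pi_1(Y_0')$, since it is carried by a section isomorphic to $\PP^1$. So the kernel $R$ of $P\to\pi_1(Y_0')$ contains $\phi(u)u^{-1}$ for every monodromy automorphism $\phi$ and every $u\in P$. By Step 1, Lemma \ref{lem:group} applies to $R$, whichever fibre over $B^o$ is used.

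Let $C'$ be a component of the preimage of $C_0$ in $Y_0'$. On a dense open subset of $C'$, the corresponding divisor consists of $N$ distinct smooth points of $F_0$, and the map $Y_0'\to\PP^1$ is smooth. Take a loop in this subset and push it into a nearby fibre. We obtain, up to conjugacy, an element $(v_1,\dots,v_N)\in P$ in which each $v_h$ is conjugate to a loop in one of the subsurfaces $F^{(i)}$. In particular $v_h\in V$.

The sum of these loops in $\bigoplus_iH_1(F^{(i)})$ maps to zero in $H_1(F_\tau)$, by the definition of $P$. By Step 2, $v_1\cdots v_N\in[V,\Pi]$. So the loop is trivial in $\pi_1(Y_0')$ by Lemma \ref{lem:group}. Such loops generate the fundamental group of the normalization of $C'$. Thus $C'$ is $\pi_1$-trivial, and $C_0$ is $\pi_1$-small.

Finally, apply Lemma \ref{lem:section} to $Y_0\to\PP^1$, and then Lemma \ref{lem:trivial} to the resulting curve. Neither step changes the fundamental group. The second step multiplies the self-intersection by the degree of the covering, so it remains positive. We obtain the required pair $(Y,C)$.
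\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Take $Y\times\PP^{d-2}$ and $D=C\times\PP^{d-2}$. Let $H$ be the sum of the pullbacks of an ample divisor on $Y$ and of a hyperplane. Then $D$ is prime and $\pi_1$-trivial, and $D^2\cdot H^{d-2}=C^2>0$.
\end{proof}

\end{document}
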